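# Surface critical exponents and continuum limit of the φ⁴ and Ising models on a half-space in dimensions d ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borji and Kopper renormalized φ⁴₄ theory on a half-space to all orders of perturbation theory. We treat the lattice model non-perturbatively, at any coupling, together with the nearest-neighbour Ising model, in every dimension $d\ge4$. We prove that the ordinary surface transition has exponents $\eta_\parallel=2$, $\eta_\perp=1$, $\gamma_1=\frac12$ and $\gamma_{11}=-\frac12$. We also prove that the critical field converges to the massless Gaussian free field with Dirichlet boundary condition. For $d=4$ this convergence is along a set of scales of logarithmic density one.

## 1. Introduction

### 1.1 Setting

Let $d\ge4$. Let $\rho$ be either $\frac12(\delta_1+\delta_{-1})$ (Ising) or $e^{-gt^4-\nu t^2}dt$ with any $g>0$, $\nu\in\mathbb R$ (φ⁴). For finite $U\subset\mathbb Z^d$, let $\langle\cdot\rangle_{U,\beta}$ be the probability measure proportional to
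$$\exp\Big(\beta\sum_{\{x,y\}\subset U,\ |x-y|=1}\varphi_x\varphi_y\Big)\prod_{x\in U}\rho(d\varphi_x).$$
For infinite $U$ take the monotone limit. Put $G_{U,\beta}(x,y)=\langle\varphi_x\varphi_y\rangle_{U,\beta}$. An omitted $U$ means $\mathbb Z^d$, an omitted $\beta$ means the bulk critical point $\beta_c$, and $G(x)=G(0,x)$. Constants may depend on $d$ and $\rho$.

Let $H=\{x\in\mathbb Z^d:x_1\ge1\}$, $\bar x=(-x_1,x_2,\dots,x_d)$ and $\|x\|=\max(1,|x|)$. For $x,y\in H$ define
$$D_\beta(x,y)=G_\beta(x-y)-G_\beta(x-\bar y),\qquad \Gamma_\delta(x,y)=\frac1{\|x-y\|^{d-2}}\Big(\frac{x_1y_1}{|x-\bar y|^2}\Big)^{1-\delta}.$$
Let $\mathfrak g$ be the Green function of $-\Delta$ on $\mathbb R^d$.

### 1.2 Previous results

Borji and Kopper [BK1, BK2] proved perturbative renormalizability of the half-space theory and analysed its surface counterterms. Their motivation is the theory of surface critical behaviour [BH, LR, DD], which predicts the exponents above for $d\ge4$.

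The semi-infinite Ising model is exactly solved for $d=2$ [MW]. For $d\ge3$, Fröhlich and Pfister [FP] studied its phase diagram. Ge, Li, Mei and Xia [GLMX] recently proved sharpness of the surface transition and exponential decay off criticality.

In the bulk, scaling limits are Gaussian for $d\ge5$ [A, F] and for $d=4$ [ADC]. These theorems do not identify the covariance. Duminil-Copin and Panis [DP1] proved $G(x)\asymp\|x\|^{2-d}$ for $d\ge5$, and the same up to a logarithm for $d=4$.

Half-space estimates are known for high-dimensional percolation [CH, PS] and for weakly self-avoiding walk with $d>4$ [DP2]. For the Ising model, the lack of a sharp half-space upper bound, even for $d>6$, is pointed out in [EGPS, §1.1.2]. To my knowledge, none of the four exponents above was known for the nearest-neighbour Ising model in any dimension $d\ge3$, or for φ⁴₄ at any coupling.

### 1.3 New results

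**Theorem 1 (two-point function).** The following hold for all $x,y\in H$.

- If $d\ge5$, then $c\,\Gamma_0(x,y)\le G_H(x,y)\le C\,\Gamma_0(x,y)$.
- If $d=4$ and $0<\delta<\frac12$, then $c_\delta\|x-y\|^{-\delta}\,\Gamma_0(x,y)\le G_H(x,y)\le C_\delta\,\Gamma_\delta(x,y)$.

Thus $G_H(e_1,e_1+ne_2)=n^{-d+o(1)}$ and $G_H(e_1,ne_1)=n^{1-d+o(1)}$. This says $\eta_\parallel=2$ and $\eta_\perp=1$.

**Theorem 2 (surface susceptibilities).** Let $\chi_1(\beta)=\sum_{y\in H}G_{H,\beta}(e_1,y)$ and $\chi_{11}(\beta)=\sum_{y_1=1}G_{H,\beta}(e_1,y)$. Then $\chi_{11}(\beta_c)<\infty$, and as $\tau=\beta_c-\beta\downarrow0$,
$$\chi_1(\beta)=\tau^{-1/2+o(1)},\qquad \chi_{11}(\beta_c)-\chi_{11}(\beta)=\tau^{1/2+o(1)}.$$
For $d\ge5$, $\chi_1(\beta)\asymp\tau^{-1/2}$.

**Theorem 3 (continuum limit).** There are a nonincreasing function $Z$, with $c/\log L\le Z(L)\le C$ for $L\ge2$, and a set $\mathcal L\subset[1,\infty)$ of logarithmic density one, with the following property. For $f\in C_c^\infty((0,\infty)\times\mathbb R^{d-1})$, the law under $\langle\cdot\rangle_H$ of
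$$\Phi_L(f)=\big(Z(L)L^{d+2}\big)^{-1/2}\sum_xf(x/L)\varphi_x$$
converges, as $L\to\infty$ in $\mathcal L$, to the centred Gaussian law with variance
$$\iint f(\xi)\,[\mathfrak g(\xi-\eta)-\mathfrak g(\xi-\bar\eta)]\,f(\eta)\,d\xi\,d\eta .$$
One can take $Z$ constant and $\mathcal L=[1,\infty)$ if $d\ge5$, or if $d=4$ and $|x|^2G(x)\not\to0$.

The last condition is expected always to hold, and is known at weak coupling [ST].

These results are stable under surface interactions. Add $\frac s2\sum\mathsf A(u,v)\varphi_u\varphi_v$ to the exponent of the measure on $H$. Here $\mathsf A$ is either the adjacency matrix of the layer $\{x_1=1\}$, with $s\ge-\beta_c$, or, for φ⁴, the identity on that layer (a Robin term). Let $s_*$ be the supremum of those $s$ for which $\chi_{11}(\beta_c)$ is finite.

**Theorem 4 (surface interactions).** We have $s_*>0$. Theorems 1 and 3 hold for every $s<s_*$, with the lower bounds restricted to $x_1,y_1\ge2$ if $s<0$.

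The bare coupling is fixed throughout. We do not determine the logarithmic corrections in $d=4$, the spontaneous surface magnetization exponent, or the behaviour for $s\ge s_*$.

### 1.4 Method

For φ⁴ and $U\subset H$ we prove $D\le G_H$ and
$$G_U(x,y)\le D(x,y)+12g\sum_{w\in U}D(x,w)\,G(w-\bar w)\,G_U(w,y).$$
So the one-loop surface tadpole, built from exact bulk propagators, bounds the error in the method of images at every coupling. The proof uses the folded currents of [ADTW]. The same kernel was used in [DP1] to bound $G$ from below.

We apply the inequality with $U=H+Re_1$. For $d\ge5$, this makes $1/R$ a small parameter. For $d=4$ the tadpole is marginal. There we gain a factor $o(1)$ by showing that two long currents started side by side must meet (Section 4).

### 1.5 Known facts used

Call $\pm e_i$ and $\pm e_i\pm e_j$ ($i\ne j$) *roots*. The following hold for both models and $\beta\le\beta_c$.

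**(F1)** The Griffiths and Lebowitz inequalities hold. The bulk measure is reflection positive in the planes $v\cdot x\in\frac12|v|^2\mathbb Z$, for each root $v$. The Messager–Miracle-Solé (MMS) inequality [MMS, He] gives $G_\beta(x+v)\le G_\beta(x)$ when $v\cdot x\ge0$. Hence $G_\beta(|x|_1e_1)\le G_\beta(x)\le G_\beta(|x|_\infty e_1)$. The same monotonicity holds for $G_H$ in the displacement parallel to the wall.

**(F2)** The infrared bound [FSS] gives $\hat G_\beta(p)\le C|p|^{-2}$ on $[-\pi,\pi]^d$ for $\beta<\beta_c$, and $G(x)\le C\|x\|^{2-d}$.

**(F3)** By [DP1, §1], there is a length $\ell=\ell(\beta)=\tau^{-1/2+o(1)}$, with $\ell(\beta_c)=\infty$ and with $\ell\asymp\tau^{-1/2}$ if $d\ge5$, such that
$$G_\beta(x)\le C\min(\|x\|,\ell)^{2-d}e^{-c|x|/\ell}.$$
For $2\le|x|\le\ell$, $G_\beta(x)$ is at least $c|x|^{2-d}$ if $d\ge5$, and at least $c|x|^{-2}/\log|x|$ if $d=4$.

**(F4)** By [A, F, ADC], for $f\in C_c(\mathbb R^d)$ the bulk critical fourth cumulant of $\sum f(x/L)\varphi_x$ is $o(\Sigma_L^2)$. Here $\Sigma_L$ is the variance of $\sum_{|x|_\infty\le L}\varphi_x$.

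**(F5)** By the Lee–Yang theorem [N], a finite nonnegative combination $X$ of spins, with cumulants $u_2,u_4$, satisfies $|\log\langle e^{zX}\rangle-u_2z^2/2|\le|u_4|z^4/24$ for real $z$.

## 2. The bulk two-point function

Write $\nabla_vf(x)=f(x+v)-f(x)$ and $\Delta_vf(x)=f(x+v)+f(x-v)-2f(x)$.

**Lemma 2.1.** If $v$ is a root, $v\cdot x\ge n\ge1$ and $m\le3$, then $|\nabla_v^mG_\beta(x)|\le Cn^{-m}G(\lfloor n/8\rfloor e_1)$.

*Proof.* We may assume $n$ is large. Let $\vartheta$ be the reflection in $v^\perp$. By (F1), $(\delta_x,\delta_y)=G_\beta(y-\vartheta x)$ defines a nonnegative form on functions supported in $\{v\cdot x\ge0\}$, and translation by $v$ is a nonnegative self-adjoint contraction $\mathsf T$.

Write $x=x'+kv$ with $k=\lfloor n/2\rfloor$, and let $j=\lfloor k/4\rfloor$. Then
$$\nabla_v^mG_\beta(x)=\big(\mathsf T^j\delta_0,\ \mathsf T^{k-2j}(\mathsf T-1)^m\,\mathsf T^j\delta_{x'}\big).$$
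The middle operator has norm at most $Cn^{-m}$. By MMS, both vectors have squared norm at most $G(2je_1)$. ∎

**Lemma 2.2.** For $\beta\le\beta_c$, $0\le D_\beta\le C\Gamma_0$.

*Proof.* For $k\ge0$ and $z\perp e_1$, put $h(k,z)=G_\beta(ke_1+z)-G_\beta((k+1)e_1+z)\ge0$. Telescoping and using evenness in the first coordinate gives
$$h(k,z+e_2)+h(k,z-e_2)=-\tfrac12\sum_{|j|\le k}\big(\Delta_{e_2+e_1}+\Delta_{e_2-e_1}-2\Delta_{e_2}\big)G_\beta(je_1+z).\tag{2.1}$$

We claim that $h(k,z)\le C(k+1)\|ke_1+z\|^{-d}$. If $k\ge|z|_\infty/4$ or $z$ is bounded, use (F2) and Lemma 2.1 with $m=1$. Otherwise assume by symmetry that $z_2=|z|_\infty$, and use (2.1) and Lemma 2.1 with $m=2$.

Sum over $|x_1-y_1|\le k<x_1+y_1$. With $r=\|x-y\|$, this gives $D_\beta\le Cx_1y_1r^{-d}$. Also $D_\beta\le Cr^{2-d}$. Finally, $|x-\bar y|^2=|x-y|^2+4x_1y_1$ shows that
$$\Gamma_0(x,y)\asymp r^{-d}\min(x_1y_1,r^2).\tag{2.2}$$
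The lemma follows. ∎

Qiu [Q] recently derived rotational invariance of critical two-point functions from reflection positivity in coordinate and diagonal planes. The next proposition uses the same reflections. We prove the form we need and claim no priority for bulk isotropy.

**Proposition 2.3.** There are $Z$ and $\mathcal L$, with the bounds and density stated in Theorem 3, such that the following hold. Write $Z_\infty=\lim Z(L)$.

1. Either $Z_\infty>0$ and $\mathcal L=[1,\infty)$, or else $d=4$ and $G(x)=o(|x|^{-2})$.
2. For large $L\in\mathcal L$ and $|x|\ge L/\log^2L$, we have $G(x)\le CZ(L)|x|^{2-d}$.
3. Along $\mathcal L$, $L^{d-2}G(\lfloor L\xi\rfloor)/Z(L)\to\mathfrak g(\xi)$, both as measures and locally uniformly on $\mathbb R^d\setminus\{0\}$.

*Proof.* **Concavity.** Let $\beta<\beta_c$, let $v$ be a root, and let $q\perp v$. Put $g_n=\sum_{v\cdot x=n}G_\beta(x)e^{iq\cdot x}$. This sequence is even and decays exponentially. By reflection positivity, $(g_{n+m})_{n,m\ge0}$ is nonnegative definite. Hence $g_n=\int\lambda^{|n|}dm(\lambda)$ for a positive measure $m$ on $(-1,1)$. With $u=1-\cos s$,
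$$\hat G_\beta(q+sv)=\int\frac{dm(\lambda)}{a_\lambda(u)},\qquad a_\lambda(u)=\frac{(1-\lambda)^2+2\lambda u}{1-\lambda^2}>0 .$$
By Cauchy–Schwarz, $1/\hat G_\beta(q+sv)$ is the infimum of $\int\psi^2a_\lambda(u)\,dm$ over $\psi$ with $\int\psi\,dm=1$. It is therefore concave in $u$.

For $v=e_i$, reflection positivity between sites puts $m$ on $[0,1)$. So $\hat G_\beta(p)\le\hat G_\beta(|p|_\infty e_1)$ on $[-\pi,\pi]^d$.

**Definition of $Z$.** By concavity, $z_\beta(s)=2(1-\cos s)\hat G_\beta(se_1)$ is nondecreasing on $(0,\pi]$. This is the monotonicity behind the sliding-scale infrared bound of [ADC]. By (F2), $z_\beta\le C$. By Helly's theorem, $z_\beta\to z$ pointwise along some sequence $\beta\uparrow\beta_c$. Set $Z(L)=z(1/L)$.

For $r=|x|\ge1$, MMS gives
$$G_\beta(x)\le Cr^{-d}\sum_ye^{-|y|^2/r^2}G_\beta(y)=C'\int_{\mathbb R^d}e^{-r^2|p|^2/4}\,\hat G_\beta(p)\,dp .$$
Split the integral at $|p|=\Lambda/r$ and let $\beta\uparrow\beta_c$. This gives
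$$G(x)\le C|x|^{2-d}\big(Z(|x|/\Lambda)+\Lambda^{-1}\big),\qquad1\le\Lambda\le|x|.\tag{2.3}$$
Take $\Lambda=|x|^{1/2}$ and use (F3). We get $Z_\infty>0$ for $d\ge5$, and $Z(L)\ge c/\log L$ for $d=4$. Also, $Z_\infty=0$ implies $G(x)=o(|x|^{-2})$.

**Definition of $\mathcal L$.** If $Z_\infty>0$, let $\mathcal L=[1,\infty)$. Otherwise let $\mathcal L$ consist of the large $L$ with
$$Z(L/\log^4L)\le\big(1+(\log L)^{-1/2}\big)Z(L\log^4L).$$
The function $k(s)=-\log Z(e^s)$ is nondecreasing and $O(\log s)$. So
$$\int_n^{2n}[k(s+4\log s)-k(s-4\log s)]\,ds=O(\log^2n).$$
The set of $s\in[n,2n]$ with $e^s\notin\mathcal L$ thus has measure $O(\sqrt n\log^2n)$, and $\mathcal L$ has logarithmic density one. Item 2 follows from (2.3) with $\Lambda=\log^2L$.

**Identification of the limit.** Let $L_n\to\infty$ in $\mathcal L$, and put
$$F_n(p)=L_n^2Z(L_n)/\hat G_{\beta_n}(p/L_n).$$
Choose $\beta_n$ from the Helly sequence so close to $\beta_c$ that:

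- $F_n(se_1)\to s^2$ for all $s>0$ (by monotonicity, rational $s$ suffice);
- $z_{\beta_n}(\log^4L_n/L_n)\le2Z(L_n)$ for large $n$;
- $G_{\beta_n}/G\to1$ uniformly on $|x|\le L_n^2$.

Let $F:\mathbb R^d\to[0,\infty]$ be any cluster point of $(F_n)$ in the product topology. It has the lattice symmetries. For each root $v$ and $q\perp v$, the map $t\mapsto F(q+\sqrt t\,v)$ is concave on $[0,\infty)$.

A concave function on $[0,\infty)$ that is bounded below is nondecreasing. So $F$ does not decrease under a *move* $p\mapsto p+sv$ with $s\ge0$ and $v\cdot p\ge0$. Up to symmetry, such moves lead from $|p|_\infty e_1$ to $p$, and from $p$ to $|p|_1e_1$. Hence $|p|_\infty^2\le F(p)\le|p|_1^2$.

The function $W(p)=F(p)-|p|^2$ has the same concavity and vanishes on the axes. Since $W(q+se_i)\ge-|q|^2$ for $q\perp e_i$, it is nondecreasing in each $|p_i|$. Thus $W\ge0$. It follows that $W$ does not decrease under any move, so $W(p)\le W(|p|_1e_1)=0$. We conclude that $F_n(p)\to|p|^2$ for every $p$.

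On $[-\pi L_n,\pi L_n]^d$ we have $1/F_n(p)\le C(|p|^{-2}+|p|^{-1})$. For $|p|\le\log^4L_n$ this follows from the choice of $\beta_n$. For larger $p$ it follows from (F2) and the lower bound on $Z$. Dominated convergence now gives item 3 against smooth test functions, and hence as positive measures.

Near any $\xi\ne0$, $G$ decreases along a basis $(v_i)$ of $\mathbb Z^d$ made of roots with $v_i\cdot\xi>0$. So $G(x)$ lies between its averages over the two sets $x\pm\sum_i[0,\epsilon L]v_i$. This gives locally uniform convergence. ∎

## 3. Folded currents

### 3.1 Clusters

Consider an Ising model on a finite graph with couplings $J_{ab}\ge0$, and call its vertices *spins*. A current $\mathbf n$ assigns a nonnegative integer to each edge and has weight $\prod J_{ab}^{\mathbf n_{ab}}/\mathbf n_{ab}!$. Its *sources* are the spins of odd degree. We write $ab$ for $\{a\}\triangle\{b\}$.

Let $\mathcal Z$ be the total weight of sourceless currents, and let $S(a,b)=\langle\sigma_a\sigma_b\rangle$. A subscript $A$ means that the spins of $A$ are deleted, with $S_A(a,b)=0$ if $a$ or $b$ lies in $A$. Griffiths' inequalities give
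$$S_A\le S,\qquad\mathcal Z_{A\cup B}\,\mathcal Z\ge\mathcal Z_A\,\mathcal Z_B.\tag{3.1}$$

For $A\ni a,b$, let $\zeta^{ab}(A)$ be the total weight of pairs of currents inside $A$, with sources $(ab,\emptyset)$, whose sum connects all of $A$. Then
$$\mu^{ab}(A)=\zeta^{ab}(A)\,\mathcal Z_A^2/\mathcal Z^2$$
is $S(a,b)$ times the law of the cluster of $a$ in a pair of independent currents with these sources. The switching lemma [A] and [ADC, Proposition A.3] give
$$\begin{gathered}\mu^{ab}[1]=S(a,b),\qquad\mu^{ab}[t\in A]=S(a,t)S(t,b),\\ \mu^{ab}[t,s\in A]\le S(a,t)S(t,s)S(s,b)+S(a,s)S(s,t)S(t,b).\end{gathered}\tag{3.2}$$

Define the weight of $k$ disjoint clusters by
$$T(a_1b_1|\cdots|a_kb_k)=\sum_{A_1,\dots,A_k\text{ disjoint}}\ \prod_i\zeta^{a_ib_i}(A_i)\ \mathcal Z_{\cup A_i}^2/\mathcal Z^2 .$$
If the other sets are fixed and have union $B$, then $A_i$ is summed against $\mu_B^{a_ib_i}$. In particular $T\le\prod S(a_i,b_i)$. Aizenman's formula [A] for the fourth cumulant $U_4$ reads
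$$\frac{T(ax|by)}{S(a,x)S(b,y)}=\mathbf P^{ax,by}[a\not\leftrightarrow b]=1+\frac{U_4(a,x,b,y)}{2S(a,x)S(b,y)},\tag{3.3}$$
where connection refers to the sum of independent currents with sources $ax$ and $by$.

We use the Simon–Lieb inequality [Si, Li] in the following form (see [GLMX, Lemma 2.5]). For $x\notin B$,
$$S(x,y)\le S_B(x,y)+\sum_{a\notin B,\ b\in B}S_B(x,a)J_{ab}S(b,y).\tag{3.4}$$

### 3.2 Approximation

We work in the box $[-M,M]^d$ with $N$ spins at each site. For Ising, $N=1$ and we set $\varepsilon=1$.

For φ⁴ we use the Simon–Griffiths approximation [SG]. The field $\varphi_x$ is replaced by $\alpha_N$ times the sum of the spins at $x$, where $\alpha_N^4\sim1/(12gN^3)$. Spins at the same site have coupling $J_N\sim1/N$, and spins at adjacent sites have coupling $\beta\alpha_N^2$. Finite-volume moments converge as $N\to\infty$.

Set $\varepsilon=(N\alpha_N)^{-2}$, so that $N\varepsilon^2\to12g$. By permutation symmetry within sites, the correlation of $2k$ distinct spins, divided by $\varepsilon^k$, converges to the φ⁴ correlation of their sites.

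*In the limit* means that we take the upper limit as $N\to\infty$ and then $M\to\infty$, with all sites fixed.

### 3.3 Folding

Let $\Pi$ be the set of spins on $\{x_1=0\}$, and identify $H$ with its spins. Fold a current by adding its part on edges meeting $H$ to the mirror image of its part on edges meeting $\bar H$. Let $\mathcal C\supset\Pi$ be the set of spins connected to $\Pi$ in the folded current. Let $\mathbf E$ denote expectation for a sourceless current.

If $a\in\mathcal C$, choose a path from $a$ to $\Pi$ in the folded multigraph and move each of its edges to the other side of the mirror. This preserves the folded current and changes the sources by $a\bar a$. It is the switching principle for reflected currents of [ADTW] and [DP1, §2.2]. It gives
$$\mathbf E[1_{a\in\mathcal C}]=S(a,\bar a),\qquad\Big\langle\prod_i(\sigma_{a_i}-\sigma_{\bar a_i})\Big\rangle=\mathbf E\Big\langle\prod_i(\sigma_{a_i}-\sigma'_{a_i})\Big\rangle_{H\setminus\mathcal C}\tag{3.5}$$
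for $a,a_i\in H$. Here $\sigma,\sigma'$ are independent Ising configurations on $H\setminus\mathcal C$, extended by zero on $\mathcal C$.

To obtain the second identity, expand its left side in currents. Terms in which some $a_i$ lies in $\mathcal C$ cancel in pairs, by switching at the first such $i$. In the remaining terms, condition on $\mathcal C$. The currents on $H\setminus\mathcal C$ and on its mirror image are then independent.

With two factors, (3.5) says
$$\mathbf E\,S_{\mathcal C}(a,x)=S(a,x)-S(a,\bar x)=:\tilde D(a,x).\tag{3.6}$$
Write $\varphi(f)=\sum f(x)\varphi_x$ and $\bar f(x)=f(\bar x)$. Use (3.5) with two and with four factors, then Griffiths' inequality, and pass to the limit. For finitely supported $f\ge0$ on $H$ we get
$$D_\beta\le G_{H,\beta},\qquad\langle\varphi(f-\bar f)^4\rangle\le2\langle\varphi(f)^4\rangle_H+6\langle\varphi(f)^2\rangle_H^2 .\tag{3.7}$$

We need two more identities. For $A\subset H$ and $b\in H$,
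$$\tilde\mu^{ax}(A):=\mathbf E\,\mu_{\mathcal C}^{ax}(A)=\zeta^{ax}(A)\frac{\mathcal Z_{A\cup\bar A}}{\mathcal Z},\qquad\mathbf E[\mu^{ax}_{\mathcal C}(A)1_{b\in\mathcal C}]=\tilde\mu^{ax}(A)\,S_{A\cup\bar A}(b,\bar b).\tag{3.8}$$
Indeed, consider currents with sources $ax$ in which the folded cluster of $a$ is $A$. Decomposing their weight according to $\mathcal C$ gives the expectations. Alternatively, such a current consists of a pair counted by $\zeta^{ax}(A)$ and a sourceless current off $A\cup\bar A$. The first identity of (3.5) applies to the latter, which gives the right sides.

Summing over $A$ yields
$$K(x,a,b):=\mathbf E[S_{\mathcal C}(x,a)1_{b\in\mathcal C}]\le\tilde D(x,a)\,S(b,\bar b).\tag{3.9}$$

Put $V(w)=G(w-\bar w)\le Cw_1^{2-d}$. For sites $x,w\in H$ and any spin $\mathsf x$ at $x$, define $\mathcal K_\beta(x,w)$ as the value in the limit of
$$1_{x=w}\,S(\mathsf x,\bar{\mathsf x})+\sum_{b\text{ at }w}\ \sum_{a\in H}J_{ab}\,K(\mathsf x,a,b).$$

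**Proposition 3.1.** For $\beta\le\beta_c$, $U\subset H$ and $x,y\in U$,
$$G_{U,\beta}(x,y)\le D_\beta(x,y)+\sum_{w\in U}\mathcal K_\beta(x,w)\,G_{U,\beta}(w,y).\tag{3.10}$$
For φ⁴, $\mathcal K_\beta(x,w)\le12gD_\beta(x,w)V(w)$. For Ising, $\mathcal K_\beta(x,w)\le\big(1_{x=w}+\beta\sum_{w'\sim w}D_\beta(x,w')\big)V(w)$. In both cases $\mathcal K_\beta(x,w)\le C\Gamma_0(x,w)V(w)$.

*Proof.* By monotone convergence we may take $U$ finite. Let $S^U$ be the two-point function of the spins in $U$, and apply (3.4) to it with $B=\mathcal C$. Bound $S^U_{\mathcal C}\le S_{\mathcal C}$ and take expectations. By (3.5) and (3.6),
$$S^U(\mathsf x,\mathsf y)\le\tilde D(\mathsf x,\mathsf y)+S(\mathsf x,\bar{\mathsf x})S^U(\mathsf x,\mathsf y)+\sum_{a,b}K(\mathsf x,a,b)J_{ab}S^U(b,\mathsf y).$$
Average over the spins $\mathsf y$ at $y$, divide by $\varepsilon$, and pass to the limit. This gives (3.10).

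The bounds on $\mathcal K_\beta$ follow from (3.9) and Lemma 2.2. For φ⁴, pairs $a,b$ at the same site carry the factor $N^2J_N\varepsilon^2\to12g$. The term $S(\mathsf x,\bar{\mathsf x})$, the terms with $a=\mathsf x$, and the pairs at adjacent sites each contribute $O(\varepsilon)\to0$. ∎

## 4. The gain in dimension four

**Proposition 4.1.** Let $d=4$. Then $\mathcal K(x,w)=o(|x-w|^{-2})\,V(w)$ as $\min(|x-w|,w_1)\to\infty$.

If $Z_\infty=0$, this follows from $D\le G$ and Proposition 2.3(1). So assume $Z_\infty>0$. Then $G(x)\sim Z_\infty\mathfrak g(x)$ as $x\to\infty$. In particular $G(x+u)/G(x)\to1$ for fixed $u$. All estimates on spins in this section are understood in the limit of §3.2.

For Ising, fix a unit vector $e$, and call $(t,t+e)$ a *link*. For φ⁴, put $e=0$, and call any ordered pair of distinct spins at one site a *link*. Let $\theta>0$ be the limit of $\sum_{t'}J_{tt'}$ over the links starting at $t$. Let $\omega=\lim N\varepsilon^2>0$.

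Take a link $(a,b)$ at sites $(0,e)$, and spins $\mathsf x$ at $x$ and $\mathsf y$ at $e+y$, all four distinct. Let $\kappa(x,y)\in[0,1]$ be the limit of the ratio (3.3). By its last expression, this limit exists and is unchanged if all four sites are translated. Put
$$\kappa^*=\limsup_{|x|,|y|\to\infty}\kappa(x,y).$$
Steps 1–4 show that $\kappa^*=0$, a phenomenon anticipated in [P, §1.4.2]. Step 5 deduces the proposition.

We use the following elementary comparison twice. Suppose a measure $m$ is carried by $\Omega$, that $m\ge m'$ on $\Omega$, and that $m[1]\le m'[1]$. Then for $F\ge0$,
$$m[F]\le m'[F]+m'[\Omega^c]\,\sup F.\tag{4.1}$$

### Step 1. A concentrated variable

This device comes from the mixing argument of [ADC]. Let
$$\mathcal A_r=\{r\le|u|\le r^2\},\qquad B_r=\sum_{u\in\mathcal A_r}G(u)^2\asymp\log r,\qquad\pi_r(u)=1_{u\in\mathcal A_r}\,G(u)^2/B_r .$$
The probability $\pi_r$ is symmetric, and $\sum_u|\pi_r(u+v)-\pi_r(u)|\to0$ as $r\to\infty$ for fixed $v$.

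For a spin $a$ at site $w$, put $X_a(A)=\sum_tc_t1_{t\in A}$, where $c_t=\pi_r(u)/(NS(a,t))$ for $t$ at $w+u$. By (3.2), as the site of $\mathsf x$ tends to infinity,
$$\frac{\mu^{a\mathsf x}[(1-X_a)^2]}{S(a,\mathsf x)}\le q_r^2+o(1),\qquad q_r^2:=2\sum_{u,u'}\pi_r(u)\pi_r(u')\frac{G(u-u')}{G(u')}-1 .\tag{4.2}$$
For φ⁴, coincident spins contribute only $O(1/(N\varepsilon))\to0$.

We have $q_r\to0$ as $r\to\infty$. To see this, fix a small $\eta>0$.

- Pairs with $|u|\le\eta|u'|$ have mass at most $\frac12$, and their ratio is $1+O(\eta)+o(1)$.
- Pairs with $|u'|\le\eta|u|$ have ratio $O(\eta^2)$.
- The remaining pairs contribute at most $C_\eta/B_r$.

We will insert the inequality $1\le X_a+|1-X_a|$ into cluster sums, and bound the second term by (4.2) and Cauchy–Schwarz.

### Step 2. The function κ is usually close to κ*

Insert this inequality for the cluster of $a$. Given the cluster $B$ of $b$, we have $\mu_B^{a\mathsf x}[t\in A]\le S_B(a,t)S(t,\mathsf x)$. Therefore
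$$T(a\mathsf x|b\mathsf y)\le\sum_tc_t\,T(at|b\mathsf y)\,S(t,\mathsf x)+S(b,\mathsf y)\,\mu^{a\mathsf x}[|1-X_a|].$$
So $\kappa(x,y)\le\sum_u\pi_r(u)\kappa(u,y)+q_r+o(1)$ as $x,y\to\infty$. Repeat the argument in the second variable, with $r'\ge2r^2$. This gives
$$\kappa^*\le\sum_{u,u'}\pi_r(u)\pi_{r'}(u')\kappa(u,u')+q_r+q_{r'} .$$
On the support of this sum, $\kappa\le\kappa^*+o(1)$ as $r\to\infty$. Hence, uniformly in $r'\ge2r^2$,
$$\sum_{u,u'}\pi_r(u)\pi_{r'}(u')\,|\kappa(u,u')-\kappa^*|\to0\qquad(r\to\infty).\tag{4.3}$$

### Step 3. Two distant links

Let $(t,t')$ and $(s,s')$ be links starting at sites $v$ and $v'$. We claim that
$$\limsup_{v\to\infty}\ \limsup_{v'\to\infty}\ \limsup_{x\to\infty}\ \frac{T(at|t's|s'\mathsf x)}{S(a,t)S(t',s)S(s',\mathsf x)}\le(\kappa^*)^2 .\tag{4.4}$$

Call the three clusters $A_1,A_2,A_3$. Insert $1\le X_{t'}(A_2)+|1-X_{t'}(A_2)|$, with $r$ large compared with $|v|$. The second term contributes at most $q_r+o(1)$ to the ratio. The first contributes to $T$ at most
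$$\sum_zc_z\sum_{A_1,A_3}m(A_1,A_3)\,S_{A_1}(t',z)\,S_{A_3}(z,s),$$
where $m(A_1,A_3)$ is the summand defining $T(at|s'\mathsf x)$.

By (3.1), $m\ge m':=\mu^{at}\otimes\mu^{s'\mathsf x}$ on disjoint pairs, and $m[1]\le m'[1]$. By (3.2),
$$m'[A_1\cap A_3\ne\emptyset]\le C\varepsilon^2\sum_wG(w)G(w-v)G(w-v')G(w-x).$$
This is $o(m'[1])$ as $x\to\infty$ and then $v'\to\infty$. So (4.1) lets us replace $m$ by $m'$, and the sum then factorizes. The ratio in (4.4) is thus at most
$$\sum_u\pi_r(u)\,\kappa(-v,u)\,\kappa(v+e+u-v',\,x-v'-e)+q_r+o(1).$$
Let $x$, $v'$, $r$ and $v$ tend to infinity, in that order. This proves (4.4).

### Step 4. Proof that κ* = 0

Fix $k$ and take scales $r_1\ll\dots\ll r_k\ll r'\ll r''$. In this step, $o(1)$ refers to sending them to infinity successively, largest first. Choose $x$ and $y$ independently with laws $\pi_{r'}$ and $\pi_{r''}$. Given these, take two independent pairs of currents, with sources $(a\mathsf x,\emptyset)$ and $(b\mathsf y,\emptyset)$.

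For the first pair, let $E_1(t)$ be the following event: some link $(t,t')$ carries total current one, and deleting it leaves $\{a,t\}$ and $\{t',\mathsf x\}$ in two distinct clusters. Define $E_2(t)$ in the same way for the second pair.

Every simple path between the two sources crosses such a link from $t$ to $t'$. So the link is unique given $t$. Moreover, $t$ is joined to the sources within the sourced current alone.

Deleting the link shows that $S(a,\mathsf x)\mathbf P[E_1(t)]=\sum_{t'}J_{tt'}T(at|t'\mathsf x)$. So for $t$ at $v\in\bigcup_j\mathcal A_{r_j}$, given $x$ and $y$,
$$\begin{aligned}\mathbf P[E_1(t)]&=(1+o(1))\,\theta\varepsilon\,G(v)\,\kappa(-v,x-v-e),\\ \mathbf P[E_2(t)]&=(1+o(1))\,\theta\varepsilon\,G(v)\,\kappa(e-v,y-v).\end{aligned}$$
Let $Y_j$ be the number of spins $t$ at sites of $\mathcal A_{r_j}$ for which both events occur, divided by $\theta^2\omega B_{r_j}$. By (4.3) and the approximate translation invariance of the measures $\pi$,
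$$\mathbb E\,Y_j=(\kappa^*)^2+o(1).$$

For distinct spins $t,s$ at sites $v,v'$, deleting two links gives
$$S(a,\mathsf x)\,\mathbf P[E_1(t)\cap E_1(s)]=\sum_{t',s'}J_{tt'}J_{ss'}\big[T(at|t's|s'\mathsf x)+T(as|s't|t'\mathsf x)\big].\tag{4.5}$$
Since $T\le\prod S$, this probability is at most $C\varepsilon^2(G(v)+G(v'))G(v-v')$. The same holds for $E_2$. Therefore
$$\mathbb E\,Y_j^2\le CB_{r_j}^{-1}+CB_{r_j}^{-2}\sum_{v,v'\in\mathcal A_{r_j}}G(v)^2G(v-v')^2\le C .$$

Now let $v\in\mathcal A_{r_i}$ and $v'\in\mathcal A_{r_j}$ with $i<j$. The second term of (4.5) contributes $O(\varepsilon^2G(v')^2)$ to the probability, and the first is controlled by (4.4). The probability is thus at most $((\kappa^*)^2+o(1))\,\theta^2\varepsilon^2G(v)G(v')$, and likewise for $E_2$. Hence $\mathbb E\,Y_iY_j\le(\kappa^*)^4+o(1)$. Combining these estimates,
$$(\kappa^*)^4\,\mathbb P\Big[\sum_jY_j=0\Big]\le\mathbb E\Big(\frac1k\sum_jY_j-(\kappa^*)^2\Big)^2\le\frac Ck+o(1).$$

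If some $Y_j>0$, the two sourced currents together join $a$ to $b$. By (3.3) and (4.3),
$$\mathbb P\Big[\sum_jY_j=0\Big]\ge\mathbb E\,\kappa(x,y)=\kappa^*+o(1).$$
So $(\kappa^*)^5\le C/k$ for every $k$. Hence $\kappa^*=0$.

### Step 5. Return to the folded current

Let $(a,b)$ be a link with $b$ at $w$, and let $\mathsf x$ be a spin at $x\in H$. Fix $r$. Now $o(1)$ refers to $\min(|x-w|,w_1)\to\infty$. Insert $1\le X_a+|1-X_a|$ in $K(\mathsf x,a,b)=\mathbf E[1_{b\in\mathcal C}\,\mu^{a\mathsf x}_{\mathcal C}[1]]$. By (3.2) and (3.8),
$$K(\mathsf x,a,b)\le\sum_tc_t\,K(t,a,b)\,S(t,\mathsf x)+S(b,\bar b)\,\tilde\mu^{a\mathsf x}[|1-X_a|].\tag{4.6}$$

*The second term.* Apply (3.2) with $\mathcal C$ deleted, and use (3.6) and $S_{\mathcal C}\le S$. We get $\tilde\mu^{a\mathsf x}[1]=\tilde D(a,\mathsf x)$ and
$$\begin{aligned}\tilde\mu^{a\mathsf x}[t\in A]&\ge S(a,t)\tilde D(t,\mathsf x)-S(a,\bar t)S(t,\mathsf x),\\ \tilde\mu^{a\mathsf x}[t,s\in A]&\le S(a,t)S(t,s)\tilde D(s,\mathsf x)+S(a,s)S(s,t)\tilde D(t,\mathsf x).\end{aligned}$$
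For $t$ in the support of $c_t$, we have $S(a,\bar t)=o(S(a,t))$ and $\tilde D(t,\mathsf x)=\tilde D(a,\mathsf x)+o(S(a,\mathsf x))$. The computation of Step 1 therefore gives
$$\tilde\mu^{a\mathsf x}[|1-X_a|]\le(q_r+o(1))\,S(a,\mathsf x).$$

*The first term.* By (3.1) and (3.8), $\tilde\mu^{at}\ge\mu^{at}$ on subsets of $H$. Also $\tilde\mu^{at}[1]\le\mu^{at}[1]$. Apply (4.1) to $F(A)=S_A(b,\bar b)$:
$$K(t,a,b)\le T(at|b\bar b)+S(b,\bar b)\,\mu^{at}[A\not\subset H].$$
If $A\not\subset H$, one of the two currents is positive on an edge $zz'$ with $z'\in\Pi$ and with $z$ joined to $a$ inside $H$. Lower that current by one on this edge, and apply the switching lemma. This gives
$$\mu^{at}[A\not\subset H]\le2\sum_{z\in H,\ z'\in\Pi}S(a,z)J_{zz'}S(z',t)\le C_r\,\varepsilon/w_1 .$$

Substituting both bounds in (4.6),
$$\frac{K(\mathsf x,a,b)}{S(a,\mathsf x)S(b,\bar b)}\le\sum_u\pi_r(u)\,\kappa(u,\bar w-w)+q_r+o(1).$$
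Since $\kappa^*=0$ and $r$ is arbitrary, the left side tends to zero. For Ising, every edge is a link for some choice of $e$. For φ⁴, only links contribute to $\mathcal K$. Proposition 4.1 follows. ∎

## 5. Proofs of the theorems

Summing over the $d-1$ coordinates parallel to the wall gives, for $0\le\delta<\frac12$,
$$\sum_{w:\,w_1=j}\Gamma_\delta(x,w)\le C_\delta\,(x_1j)^{1-\delta}(x_1+j)^{2\delta-1}.\tag{5.1}$$

**Lemma 5.1.** For $R\ge1$ and $0<\delta<\frac12$,
$$\sum_{w_1\ge R}\Gamma_0(x,w)\,w_1^{-3}\,\Gamma_0(w,y)\le\frac CR\,\Gamma_0(x,y),\tag{5.2}$$
$$\sum_{w\in H}\Gamma_{\delta/2}(x,w)\,w_1^{-2}\,\Gamma_\delta(w,y)\le C_\delta\,\Gamma_\delta(x,y).\tag{5.3}$$

*Proof.* Put $\varrho=|x-\bar y|$. Suppose first that $|w-y|\ge|x-y|/2$. Then $\varrho\le|x-y|+2y_1\le4|w-\bar y|$, so
$$\Gamma_\gamma(w,y)\le C(w_1/x_1)^{1-\gamma}\,\Gamma_\gamma(x,y)\qquad(0\le\gamma<\tfrac12).$$
Otherwise $|w-x|\ge|x-y|/2$, and the same bound holds with $x$ and $y$ exchanged. In this second case we also have $w_1\le2\varrho$.

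By (5.1), each case contributes at most $C\Gamma_0(x,y)\sum_{j\ge R}j^{-2}$ to (5.2).

In (5.3), the first case contributes at most
$$C_\delta\Gamma_\delta(x,y)\sum_{j\ge1}x_1^{\delta/2}j^{-3\delta/2}(x_1+j)^{\delta-1}\le C_\delta'\Gamma_\delta(x,y).$$
The second contributes at most
$$C_\delta\Gamma_{\delta/2}(x,y)\,y_1^{-\delta/2}\sum_{j\le2\varrho}j^{\delta/2-1}\le C_\delta'\Gamma_{\delta/2}(x,y)\,(\varrho/y_1)^{\delta/2}\le C_\delta'\Gamma_\delta(x,y),$$
because $x_1\le\varrho$. ∎

### Proof of Theorem 1

**Upper bound.** Let $H_R=H+Re_1$, and take $\delta=0$ if $d\ge5$. We claim that for $R$ large,
$$\sum_{w\in H_R}\mathcal K(x,w)\Gamma_\delta(w,y)\le\tfrac12\Gamma_\delta(x,y)\qquad(x,y\in H_R).\tag{5.4}$$
For $d\ge5$ this follows from Proposition 3.1 and (5.2).

For $d=4$, take a weighted geometric mean of the bounds in Propositions 3.1 and 4.1. For every $\eta>0$ there is then $r_0$ such that
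$$\mathcal K(x,w)\le V(w)\big[\eta\,\Gamma_{\delta/2}(x,w)+C1_{|x-w|\le r_0}\big]\qquad(w_1\ge r_0).\tag{5.5}$$
By (5.3), the left side of (5.4) is at most $(C_\delta\eta+C(r_0)R^{-2})\Gamma_\delta(x,y)$. Choose $\eta$ small and then $R$ large. This proves the claim.

For finite $U\subset H_R$, let $m=\max_{x,y\in U}G_U(x,y)/\Gamma_\delta(x,y)$. By (3.10), Lemma 2.2 and (5.4), $m\le C+m/2$. Letting $U\uparrow H_R$ gives
$$G_H(x,y)=G_{H_R}(x+Re_1,y+Re_1)\le2C\,\Gamma_\delta(x+Re_1,y+Re_1)\le C_R\,\Gamma_\delta(x,y).$$

**Lower bound.** Let $L\in\mathcal L$ be large, and let $n=\lceil L\rceil$. Take $v\in\{e_2,e_2\pm e_1\}$ and points $je_1+ne_2$ with $|j|\le L/(2d)$.

Near these points, $\nabla_v^3G=O(Z(L)L^{-d-1})$, by Lemma 2.1 and Proposition 2.3(2). So $\Delta_vG$ differs by $O(\eta Z(L)L^{-d})$ from the second difference quotient with step $\lfloor\eta L\rfloor v$. Proposition 2.3(3) then shows that $L^d\Delta_vG/Z(L)$ converges uniformly there to $\partial_v^2\mathfrak g$.

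The combination of second derivatives in (2.1) equals $2\partial_1^2\mathfrak g$, which is strictly negative in this region. Hence, at $\beta_c$,
$$h(k,(n+1)e_2)+h(k,(n-1)e_2)\ge c\,Z(L)\,(k+1)\,L^{-d},\qquad0\le k\le L/(2d).\tag{5.6}$$

Given $x,y$, put $r=\|x-y\|$, and choose $L\in\mathcal L$ with $L\ge C_0r$ for a large constant $C_0$. We can take $L=C_0r$ if $Z_\infty>0$. In general we can take $L\le C_\eta r^{1+\eta}$ for any $\eta>0$, because $\mathcal L$ has logarithmic density one.

Let $y^\pm$ have height $y_1$ and displacement $(n\pm1)e_2$ from $x$ parallel to the wall. By MMS and (3.7), $G_H(x,y)\ge G_H(x,y^\pm)\ge D(x,y^\pm)$. Sum (5.6) over those $k\le L/(2d)$ with $|x_1-y_1|\le k<x_1+y_1$. We get
$$G_H(x,y)\ge c\,Z(L)L^{-d}\min(x_1y_1,r^2).$$
Now use (2.2) and the lower bound on $Z$. ∎

### Proof of Theorem 2

Let $\psi_\beta(j)=\sum_{y_1=j}G_{H,\beta}(e_1,y)$. By Theorem 1 and (5.1), $\psi_\beta(j)\le C_\delta j^\delta$. In particular $\chi_{11}(\beta_c)<\infty$. By (F3), $\psi_\beta(j)\le C\ell e^{-cj/\ell}$. So both $\chi_1(\beta)=\sum_j\psi_\beta(j)$ and $\sum_j\psi_\beta(j)^2$ are at most $\ell^{1+o(1)}$.

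Put $g_\beta=\sum_{x_1=0}G_\beta(x)$. By (F3), $g_\beta=\ell^{1+o(1)}$, and $g_\beta\asymp\ell$ if $d\ge5$. Telescoping and MMS give
$$g_\beta\le\sum_{y\in H}D_\beta(x,y)\le2x_1g_\beta .$$
By (3.7), $\chi_1\ge g_\beta$. Hence $\chi_1=\tau^{-1/2+o(1)}$.

For $d\ge5$ and finite $U\subset H_R$, let $m=\max_{x\in U}x_1^{-1}\sum_yG_{U,\beta}(x,y)$. By (3.10) and (5.1), $m\le2g_\beta+Cm/R$. For $R$ large this gives $\chi_1\le Cg_\beta$, so $\chi_1\asymp\tau^{-1/2}$.

Lebowitz' inequality, integrated in finite volume, gives
$$\chi_{11}(\beta_c)-\chi_{11}(\beta)\le C\int_\beta^{\beta_c}\sum_j\psi_{\beta'}(j)^2\,d\beta'\le\tau^{1/2-o(1)}.$$
For the reverse bound, keep only the terms with $|y|\ge\ell^{1+\eta}$, where $\eta>0$ is arbitrary. At $\beta_c$ they sum to $\ell^{-1-\eta+o(1)}$ by Theorem 1. At $\beta$ their sum is smaller than any power of $1/\ell$ by (F3). ∎

### Proof of Theorem 3

Take $\delta=\frac14$ if $d=4$ and $\delta=0$ otherwise, and fix $R$ as in (5.4). Let $x/L$ and $y/L$ lie in a compact subset of the open half-space, with $L\in\mathcal L$. By (3.10) and Theorem 1,
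$$G_{H_R}(x,y)-D(x,y)\le C\sum_{w\in H_R}\mathcal K(x,w)\Gamma_\delta(w,y).$$
By (5.1), the terms with $w_1\le L/\log^2L$ contribute at most
$$CL^{2-d}\sum_{j\le L/\log^2L}j^{-1}(j/L)^{3/4}\le CL^{2-d}(\log L)^{-3/2}=o(Z(L))\,L^{2-d}.$$
The other terms contribute $o(Z(L))\Gamma_\delta(x,y)$. For $d\ge5$ this follows from (5.2). For $d=4$ it follows from (5.5) and (5.3), since $V(w)\le CZ(L)w_1^{-2}$ there by Proposition 2.3(2).

Translating both points by $Re_1$ changes $D$ by $o(Z(L))L^{2-d}$. Together with (3.7), this gives
$$0\le G_H(x,y)-D(x,y)\le o(Z(L))\,\|x-y\|^{2-d}.$$
By Proposition 2.3(3), $\langle\Phi_L(f)^2\rangle_H$ converges to the claimed variance, which we call $\sigma_f^2$.

Let $f\ge0$. Proposition 2.3(3) also gives $\Sigma_L\le CZ(L)L^{d+2}$. So by (F4), the bulk moment $\langle\Phi_L(f-\bar f)^4\rangle$ tends to $3(2\sigma_f^2)^2$. The second inequality of (3.7) now gives
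$$\liminf\,\langle\Phi_L(f)^4\rangle_H\ge3\sigma_f^4 .$$
Lebowitz' inequality gives the matching upper bound. The fourth cumulant therefore tends to zero, and by (F5), $\langle e^{z\Phi_L(f)}\rangle_H\to e^{z^2\sigma_f^2/2}$ for real $z$.

Write a general $f$ as $f_1-f_2$ with test functions $f_i\ge0$. The joint Laplace transform of $(\Phi_L(f_1),\Phi_L(f_2))$ is locally bounded on $\mathbb C^2$, uniformly in $L$. It converges to the Gaussian one on the positive quadrant, and hence everywhere by Vitali's theorem. The last sentence of the theorem follows from Proposition 2.3(1). ∎

### Proof of Theorem 4

For $s\le0$, Griffiths' inequalities place the correlations between those of $H+e_1$ and those of $H$. The claims then follow from the proofs above.

For $s\ge0$, write $G^s$ and $\chi^s_{11}$ for the modified critical quantities. Lebowitz' inequality gives $\partial_sG^s\le G^s\mathsf AG^s$ in finite volume. Comparison with the corresponding differential equation yields, for $s'>s$,
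$$G^{s'}\le G^s+G^s\mathsf MG^s,\qquad\mathsf M=\sum_{n\ge1}(s'-s)^n\,\mathsf A(G^s\mathsf A)^{n-1}.$$
Suppose that Theorems 1 and 3 hold at $s$, and that $2d(s'-s)\chi_{11}^s<1$.

The kernel $\mathsf M$ is a sum of convolution powers on the surface layer. If $0\le k(u)\le C\|u\|^{-p}$, then
$$k^{*n}(u)\le Cn^{p+1}\Big(\sum k\Big)^{n-1}\|u\|^{-p},$$
because one of the $n$ steps has length at least $|u|/n$. So $\mathsf M$ satisfies the upper bounds of Theorem 1. Two applications of Lemma 5.1 show that $G^{s'}$ satisfies them too. The lower bounds hold by monotonicity.

At heights of order $L$, (5.1) gives $G^s\mathsf MG^s(x,y)=O(L^{1-d+2\delta})=o(Z(L))L^{2-d}$. So the limiting variance is unchanged. For $f\ge0$ the fourth moment increases with $s$, so the fourth cumulant still tends to zero. Thus both theorems hold at $s'$.

Starting from $s=0$ shows that $s_*>0$. Since $\chi_{11}^s$ is increasing in $s$, finitely many such steps reach any $s<s_*$. ∎
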